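\documentclass[11pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm,cite}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\R}{\mathbb R}
\newcommand{\ve}{\varepsilon}
\newcommand{\pa}{\partial}
\newcommand{\one}{\mathbf 1}
\newcommand{\su}{\mathsf u}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}
\newcommand{\cF}{\mathcal F}
\newcommand{\cI}{\mathcal I}
\DeclareMathOperator{\sech}{sech}
\DeclareMathOperator{\sgn}{sgn}
\DeclareMathOperator{\osc}{osc}

\begin{document}

\title[Soliton resolution for the Euler-Poisson system]
{KdV limit for all time and soliton resolution for the Euler-Poisson system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Consider entropy solutions with energy $O(\ve^{3/2})$ of the one dimensional Euler-Poisson system for warm ions. We prove that as $\ve\to0$ the negative eigenvalues of the KdV Lax operator are conserved up to $o(1)$, uniformly on $0\le t<\infty$. They determine the solitary waves into which the solution resolves ahead of the sound cone as $t\to\infty$. We also obtain the KdV limit for arbitrary $L^2$ data, and the orbital and asymptotic stability of small solitary waves. Shocks and vacuum are allowed.
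\end{abstract}

\maketitle

\section{Introduction}
In one space dimension, warm ions in a plasma with Boltzmann electrons obey the Euler-Poisson system
\begin{equation}\label{EP}
\begin{split}
&\pa_tn+\pa_x(n\su)=0,\\
&\pa_t(n\su)+\pa_x(n\su^2+Kn)=-n\pa_x\Phi,\\
&\pa_x^2\Phi=e^{\Phi}-n .
\end{split}
\end{equation}
Here $n$ is the ion density, $\su$ the velocity and $\Phi$ the potential. The constant $K=T_i/T_e>0$ is fixed, and $V=\sqrt{1+K}$ is the sound speed. With $h(n)=n\log n-n+1$, the energy is
\[
\mathsf E=\int\tfrac12n\su^2+Kh(n)+\tfrac12\Phi_x^2+h(e^\Phi)\,dx .
\]

Washimi and Taniuti \cite{WT} derived the Korteweg-de Vries (KdV) equation for long ion-acoustic waves. Guo and Pu \cite{GP} justified it for smooth, well prepared data on each fixed interval of the KdV time; see also \cite{LLS}. The main prediction of the KdV equation, however, concerns $t\to\infty$: a disturbance sheds one soliton for each negative eigenvalue of a Schr\"odinger operator \cite{GGKM,ES}. An approximation on finite intervals cannot tell whether these solitons survive in \eqref{EP}, or whether others appear. Smooth solutions of \eqref{EP} can break down \cite{BCK}, and even the stability of one solitary wave has remained open \cite{BCM}. In this paper we prove the prediction for \eqref{EP} itself.

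\subsection{Entropy solutions and the KdV scaling}
For $|\xi|<1$ let
\[
\ell=\frac{\xi}{1-\xi^2},\qquad \eta_\xi=n^{1/(1-\xi^2)}e^{\ell\su/\sqrt K},\qquad
\mathcal W=\log n+\frac{|\su|}{\sqrt K},
\]
with $\eta_\xi=0$ and $\mathcal W=-\infty$ at vacuum. An \emph{entropy solution} is a distributional solution of \eqref{EP} with the following properties. On bounded time intervals $(n-1,n\su)$ is bounded and weakly continuous in $L^2$, $\Phi$ is bounded in $H^2$, and $\mathcal W$ is bounded above. For all $|\xi|<1$,
\begin{equation}\label{ent}
\pa_t\eta_\xi+\pa_x\big((\su+\sqrt K\xi)\eta_\xi\big)\le-K^{-1/2}\ell\,\Phi_x\eta_\xi
\end{equation}
in distributions, the initial data included. The $\eta_\xi$ are the usual convex entropies of isothermal gas dynamics \cite{HW}, and classical solutions satisfy \eqref{ent} with equality.

\begin{theorem}\label{thm0}
For every $\delta_1>0$ there is $\delta_0>0$ such that, if
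\begin{equation}\label{small}
\|(n_0-1,\su_0)\|_{L^2\cap L^\infty}\le\delta_0,
\end{equation}
then \eqref{EP} has a global entropy solution. Every entropy solution with such data satisfies $\mathsf E(t)\le\mathsf E(0)$ and $\mathcal W\le\delta_1$ for all $t\ge0$.
\end{theorem}

For BV data, global entropy solutions were constructed by Cordier and Peng \cite{CP}. What we need is the bound that is uniform in time. The proof is in the Appendix. A value $\delta_1=\delta_1(K)$ is fixed in Proposition \ref{flux}, and an entropy solution whose data satisfy \eqref{small} is then called \emph{admissible}.

Given $\ve>0$, put $\nu=3\ve/V^2$ and
\[
\ve^{1/2}(x-Vt)\to x,\quad \frac{\ve^{3/2}t}{2V}\to t,\qquad
n=1+\nu\rho,\quad \su=\nu Vu,\quad m=nu,\quad\Phi=\nu\phi .
\]
These variables are used until the Appendix. For $U=(\rho,m)$, the system becomes
\begin{equation}\label{sys}
\begin{split}
&U_t+\cF(U)_x=0,\qquad -\ve\phi_{xx}+\nu^{-1}(e^{\nu\phi}-1)=\rho,\\
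&\cF(U)=\frac{2V^2}{\ve}(m-\rho,\ \rho-m)+\Big(0,\ 2\phi_{xx}+\frac{6m^2}{n}-\nu\phi_x^2\Big).
\end{split}
\end{equation}
The scaled energy is $E=V^2\mathsf E/(9\ve^{3/2})$. For admissible solutions it is comparable to $\|U\|_{L^2}^2$. The singular terms cancel in the equation for
\[
q=\tfrac12(\rho+m).
\]
Formally $\rho$, $m$ and $\phi$ have a common limit, which solves
\begin{equation}\label{kdv}
q_t+q_{xxx}+6qq_x=0 .
\end{equation}

The solitons of \eqref{kdv} are $Q_k(x-4k^2t)$, where $Q_k=2k^2\sech^2kx$. For small $\ve$, \eqref{sys} has solitary waves $S_k(x-4k^2t)$ with $S_k=Q_k\one+O(\ve)$, where $\one=(1,1)$; see Lemma \ref{wave}. For $q\in L^2$ let $-\kappa_1(q)^2<-\kappa_2(q)^2<\cdots$ be the negative eigenvalues of $-\pa_x^2-q$, with $\kappa_j>0$. We set $\kappa_j(q)=0$ if there are fewer than $j$ of them. For a solution of \eqref{sys} we write $\kappa_j(t)=\kappa_j(q(t))$.

\subsection{Main result}
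Our main theorem requires no smoothness, decay or preparation of the data, and no closeness to a solitary wave.

\begin{theorem}\label{thm1}
Let $M,\sigma,\eta>0$. There is $\ve_0>0$ such that for $0<\ve<\ve_0$, every admissible solution with $E(0)\le M$ has the following properties.
\par 1) $|\kappa_j(t)-\kappa_j(0)|\le\eta$ for all $j\ge1$ and all $t\ge0$.
\par 2) There are an integer $N\ge0$ with $4\kappa_{N+1}(0)^2<\sigma$, numbers $k_j>0$ with $|k_j-\kappa_j(0)|\le\eta$, and functions $X_j(t)$, $1\le j\le N$, such that
\begin{equation}\label{res}
\lim_{t\to\infty}\Big\|U(t)-\sum_{j=1}^NS_{k_j}(\cdot-X_j(t))\Big\|_{L^2(x>\sigma t)}=0 .
\end{equation}
Moreover $X_j(t)/t\to4k_j^2$, and $|X_j(t)-X_l(t)|\to\infty$ for $j\ne l$.
\end{theorem}

In \eqref{res} the parameter $\ve$ is fixed and $t\to\infty$. The next theorem lets $\ve\to0$, with no restriction on the time.

\begin{theorem}\label{thm2}
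Let $q_0\in L^2(\R)$ and let $q^0$ be the solution of \eqref{kdv} with data $q_0$. Let $U^\ve$ be admissible solutions with $U^\ve(0)\to q_0\one$ in $L^2$.
\par 1) For every $T$, $\sup_{[0,T]}\|U^\ve-q^0\one\|_{L^2}\to0$.
\par 2) Let $\sigma>0$, and let $\kappa_1,\dots,\kappa_N$ be those $\kappa_j(q_0)$ with $4\kappa_j^2\ge\sigma$. There are functions $Y_j^\ve(t)$ such that
\[
\Big\|U^\ve(t)-\sum_{j=1}^NQ_{\kappa_j}(\cdot-Y^\ve_j(t))\one\Big\|_{L^2(x>\sigma t)}
+\sum_{j=1}^N\Big|\frac{Y_j^\ve(t)}t-4\kappa_j^2\Big|\to0
\]
whenever $\ve\to0$ and $t\to\infty$, at arbitrary relative rates.
\end{theorem}

In the original variables $S_1$ has speed $V+2\ve/V$. The last theorem therefore covers every solitary wave of small amplitude.

\begin{theorem}\label{thm3}
There are $\ve_0,d_0,C>0$ such that, if $0<\ve<\ve_0$ and $U$ is an admissible solution with $d:=\|U(0)-S_1\|_{L^2}\le d_0$, then
\[
\sup_{t\ge0}\inf_{y}\|U(t)-S_1(\cdot-y)\|_{L^2(\R)}\le Cd .
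\]
Moreover \eqref{res} holds with $\sigma=N=1$ and $|k_1-1|\le Cd$.
\end{theorem}

\begin{remark}
With the choice $\ve=\mathsf E(0)^{2/3}$, Theorem \ref{thm1} applies to all data that are small in $L^2\cap L^\infty$. By reflection, it describes the solution of \eqref{EP} in the region $|x|>(V+o(\mathsf E(0)^{2/3}))t$. We do not describe the remaining region, and we do not treat cold ions, $K=0$. The threshold $\ve_0$ comes from compactness and is not explicit. Uniqueness of entropy solutions is not needed, since the theorems hold for each of them.
\end{remark}

The difficulty is that the KdV approximation allows the eigenvalues to change by $o(1)$ in \emph{each} unit of time, while the part of the solution that is not made of solitons is as large as the solitons. We subtract exact solitary waves whose parameters are defined by eigenvalues. These parameters then change at a rate which is $o(1)$ times the \emph{square} of a local norm of the remainder, whatever its size. It remains to integrate this square over all time.

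For this we use the flux of energy. It has no sign for a large remainder, which may contain slower solitons. We show that at most times the solution is everywhere locally close either to a soliton or to a potential without bound states. At those times the flux has the right sign. Waves of nearly equal speeds are controlled by their repulsion. All this requires a gap in the spectrum, and a counting argument removes that assumption.

Solitary waves of \eqref{EP} were studied in \cite{CDMS,BK19}. Their linear stability is due to Bae and Kwon \cite{BK22}, and to Haragus and Scheel \cite{HS} for $K=0$. The closest nonlinear result is that of Bae, Cuccagna and Maeda \cite{BCM}. They prove local convergence to a solitary wave for solutions that are \emph{assumed} to exist and to stay $H^1$-close to it for all time. Maeda and Mizumachi \cite{MaMi} exclude small compact solutions that are slow or fast. Rousset and Sun \cite{RS} prove stability under localized three dimensional perturbations. For the Fermi-Pasta-Ulam lattice, see \cite{FP,Miz09,Miz13} for stability near one or several solitary waves, and \cite{KL,HJ} for recent work on the KdV limit.

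We borrow several ideas. Monotonicity formulas for solitons go back to Martel and Merle \cite{MM}. They are applied to the energy density in \cite{Miz09,BCM,MaMi}, and combined with a local estimate on a shorter scale in \cite{KMM,BCM}. The Miura map near a kink is used in \cite{MeV,MT}, and the repulsion of nearly equal solitons in \cite{Miz03}. Shocks are handled by the relative entropy method \cite{Daf}.

Section 2 contains the energy estimates on bounded time intervals. Section 3 gives the local description at most times. Section 4 contains the estimates on unbounded intervals, and Theorems \ref{thm1}--\ref{thm3} are proved in Section 5. We write $\|\cdot\|$ and $\la\cdot,\cdot\ra$ for the norm and inner product of $L^2$. A \emph{sequence of solutions} means a sequence of admissible solutions with $E(0)\le M$ and $\ve\to0$. Its index is usually suppressed, $o(1)$ and ``small $\ve$'' refer to it, and constants do not depend on it.

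\section{Uniform energy estimates: bounded time intervals}

\subsection{The remainder system}
A \emph{weight} is a positive function $\varpi$ whose logarithm is Lipschitz, uniformly in $\ve$. We write $\|f\|_\varpi^2=\int\varpi|f|^2$. If $\frac12\le c(x)\le2$, the kernel of $(c-\ve\pa_x^2)^{-1}$ is positive and bounded by that of $(\frac12-\ve\pa_x^2)^{-1}$. Hence this operator and $\sqrt\ve\pa_x(c-\ve\pa_x^2)^{-1}$ are uniformly bounded on weighted $L^p$ spaces. We use this without further comment.

\begin{lemma}\label{wave}
For $k$ in a compact subset of $(0,\infty)$ and small $\ve$, \eqref{sys} has an even solitary wave $S_k=(\rho_k,m_k)$ of speed $4k^2$, with potential $\phi_k$. Each of $\rho_k,m_k,\phi_k$ differs from $Q_k$ by $O(\ve e^{-1.95k|x|})$, together with its derivatives in $x$ and $k$. Each differs from $q_k=\frac12(\rho_k+m_k)$ by $O(\ve q_k)$, together with its derivatives in $x$. Moreover
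\[
e^{-2.05k|x|}\lesssim q_k\lesssim e^{-1.95k|x|},\qquad|\pa_x^iq_k|\lesssim q_k,
\]
$q_k'<0$ for $x>0$, and $-q_k'\gtrsim q_k$ for $x\ge1$.
\end{lemma}
\begin{proof}
Compare \cite{BK19}. The first equation gives $m=(1+2\ve k^2/V^2)\rho$. The second gives $\Phi=\frac12(V+2\ve k^2/V)^2(1-n^{-2})-K\log n$, which we solve for $n$. The Poisson equation becomes
\[
\phi''=4k^2\phi-3\phi^2+\ve\phi\, g(\phi,k,\ve)
\]
with $g$ smooth. Its even homoclinic orbit is found by quadrature. It depends smoothly on $(k,\ve)$, equals $Q_k$ for $\ve=0$, and decays at the rate $2k+O(\ve)$. The assertions follow.
\end{proof}

Fix $N\ge0$. Let $k_j(t)$ and $X_j(t)$ be locally Lipschitz, with $k_j$ in a fixed interval $[k_*,k^*]\subset(0,\infty)$. Put $S^j=S_{k_j}(\cdot-X_j)$ and $\bar U=\sum_{j\le N}S^j$. Bars denote quantities computed from $\bar U$; in particular $\bar\phi$ solves the Poisson equation with $\bar\rho$. The residual is
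\begin{equation}\label{R}
R=(R_1,R_2):=\bar U_t+\cF(\bar U)_x=\sum_j\big(\dot k_j\pa_kS^j-(\dot X_j-4k_j^2)\pa_xS^j\big)+\cI_x,
\end{equation}
where $\cI=\cF(\bar U)-\sum_j\cF(S^j)$. If $U'$ and $U''$ are two sums of solitary waves, then
\begin{equation}\label{pair}
\cF(U'+U'')-\cF(U')-\cF(U'')=\big(0,\ (12+O(\ve))q'q''\big),
\end{equation}
and the derivatives of the left side are $O(q'q'')$. Here the primes are labels. Indeed, the potential of $U'+U''$ is $\phi'+\phi''+\zeta$, where $(c-\ve\pa_x^2)\zeta=-\nu^{-1}(e^{\nu\phi'}-1)(e^{\nu\phi''}-1)$ with $c=1+O(\ve)$, and $q'q''$ is a weight.

Let $\Lambda$ be the convolution with an even, nonnegative $C_c^\infty$ mollifier at scale $\ve^{1/4}$. The remainders are
\[
w=(w_1,w_2)=U-\bar U,\qquad\psi=\phi-\bar\phi,\qquad p=\Lambda(q-\bar q).
\]
With $h(n|\bar n)=\bar nh(n/\bar n)$, the relative energy density is
\[
e=\frac n2(u-\bar u)^2+\frac{Kh(n|\bar n)+h(e^{\nu\phi}|e^{\nu\bar\phi})}{\nu^2V^2}+\frac{\ve\psi_x^2}{2V^2}.
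\]
We have $E'(U)=\big(V^{-2}(K\nu^{-1}\log n+\phi)-\frac\nu2u^2,\ u\big)$ and
\begin{equation}\label{expand}
E(U)=E(\bar U)+\la E'(\bar U),w\ra+\int e .
\end{equation}
Put $\theta=\psi_x-\frac{\ve}{2V^2}\psi_t$ and $\bar\theta=\bar\phi_x-\frac\ve{2V^2}\bar\phi_t$. In the Appendix we derive
\begin{equation}\label{rel}
e_t+F_x\le\mathcal P,
\end{equation}
where
\begin{align*}
F={}&\frac2\ve\Big[\frac{\nu V^2}2m(u-\bar u)^2+K\Big(\frac m\nu\log\frac n{\bar n}-\bar uw_1\Big)+\psi w_2-V^2e\Big]+2\psi\theta_x,\\
\mathcal P={}&-6\bar u_xn(u-\bar u)^2+\frac6{V^2}\Big[\bar u\psi_xw_1+\bar\theta e^{\nu\bar\phi}\,\frac{e^{\nu\psi}-1-\nu\psi}{\nu^2}\Big]\\
&-\frac n{\bar n}(u-\bar u)(R_2-\nu\bar uR_1)-\frac1{V^2}\Big(\frac{Kw_1}{\bar n}+\psi\Big)R_1 .
\end{align*}
The flux will control the density
\[
D=\psi^2+\psi_x^2+\ve^{-1}|w-\psi\one|^2 .
\]
We also set
\[
\Gamma=\sum_j\sech\frac{k_*(x-X_j)}{100},\qquad a=\int\Gamma e,\qquad\mu=\sum_j|\dot k_j|+|\dot X_j-4k_j^2| .
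\]
For $N=0$ these three quantities vanish, as do $R$ and $\mathcal P$.

By Theorem \ref{thm0}, $(n,n\su)$ stays in a compact set on which the energy density and its flux are continuous. Taylor's formula and the Poisson equation therefore give
\begin{equation}\label{el1}
\begin{gathered}
e\simeq|w|^2+\psi^2+\ve\psi_x^2\lesssim D,\qquad\int e\simeq\|w\|^2\lesssim1,\qquad\|\psi\|_{L^\infty}\lesssim\ve^{-1/4},\\
|e-\psi^2|+|n(u-\bar u)^2-\psi^2|\lesssim(\ve eD)^{1/2}.
\end{gathered}
\end{equation}
For any weight, the properties of $\Lambda$ and the Sobolev inequality on unit intervals give $\|p\|_\varpi\lesssim\|e^{1/2}\|_\varpi$ and
\begin{equation}\label{el2}
\ve^{-1/4}\big(\|p-\psi\|_\varpi+\|p_x-\Lambda\psi_x\|_\varpi\big)+\|p_x\|_\varpi+\|\psi^2\|_\varpi+\|p^2\|_\varpi\lesssim\|D^{1/2}\|_\varpi .
\end{equation}

\begin{lemma}\label{peq}
We have
\begin{equation}\label{p}
p_t+(p_{xx}+6\bar qp+3p^2)_x=-\tfrac12\Lambda(R_1+R_2)+g,
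\end{equation}
where $\|g\|^2_{H^{-2}(y-1,y+1)}\lesssim\ve^{1/2}\int_{y-2}^{y+2}D$ for all $y$.
\end{lemma}
\begin{proof}
The flux of $q-\bar q$ is
\[
\psi_{xx}+3n(u-\bar u)^2+6\bar uw_2-3\nu\bar u^2w_1-\nu\bar\phi_x\psi_x-\tfrac\nu2\psi_x^2 .
\]
By \eqref{el1} it equals $\psi_{xx}+6\bar q\psi+3\psi^2+O((1+e^{1/2})(\ve D)^{1/2})$. Apply $\Lambda\pa_x$, and use the local form of \eqref{el2} and the embedding $L^1\subset H^{-1}$.
\end{proof}

\subsection{Estimate of the flux}
For $A\ge1$ and $Z\in\R$ put
\[
\omega(x)=\sech\frac{x-Z}A,\qquad\Omega(x)=\int_{-\infty}^x\omega,\qquad0<\Omega<\pi A .
\]
The constants $4$ and $3$ below are those of the KdV equation. Their exact values matter in Section 4.

\begin{proposition}\label{flux}
Let $\delta_1$ be small, depending only on $K$. For every $\eta\in(0,1)$ there is $c>0$ such that, for large $A$ and small $\ve$,
\[
\int\omega F\le\int\omega\big(4p^3-(3-\eta)p_x^2+\eta p^2\big)-c\int\omega D+C(a+\mu^2).
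\]
\end{proposition}
\begin{proof}
Call a term negligible if it is bounded by $o(1)\int\omega D+C(a+\mu^2)$ as $A\to\infty$ and $\ve\to0$. Write $F=F_0-\psi_x^2+2\psi\theta_x$, so that $F_0$ contains no derivatives. Let $\mathcal L=\{\ve|w|>\delta_2\}$, where $\delta_2=\delta_2(K)$ is chosen below. Put $w'=w$ outside $\mathcal L$ and $w'=\psi\one$ on $\mathcal L$.

\emph{Estimate of $F_0$ outside $\mathcal L$.} Taylor's formula gives
\[
F_0=-\frac1\ve\big[K(w_2-w_1)^2+(w_2-\psi)^2\big]+P_3+O\big(\Gamma e+\ve|w|^4+\ve\psi^4\big),
\]
where
\[
P_3=3w_2^3+3w_1w_2^2+V^{-2}(Kw_1^3-3Kw_1^2w_2-2\psi^3).
\]
For $w=\psi\one$ we have $P_3=4\psi^3$. Hence, up to negligible terms, $P_3$ and the remainder are bounded by $4\psi^3+C_K\delta_2\ve^{-1}|w-\psi\one|^2$. By \eqref{el2} we may replace $\psi^3$ by $p^3$.

\emph{Estimate of $F_0$ on $\mathcal L$.} In the original variables, $\mathcal W\le0$ implies
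\begin{equation}\label{speed}
\big|n\su(\tfrac12\su^2+K\log n)\big|\le\sqrt K\big(\tfrac12n\su^2+Kh(n)\big).
\end{equation}
To see this, scale to $K=1$ and let $\tau=-\log n\ge|\su|$. The left side is at most $n\max(|\su|\tau,\frac12|\su|^3-\su^2)$. The right side is at least $n(\frac12\su^2+\frac12\tau^2+\frac16\tau^3+\frac1{24}\tau^4)$, which dominates both entries.

Now $V>\sqrt K$, and the background and $\Phi$ are uniformly $o(1)$ in the original variables. By compactness, if $\delta_1$ is small in terms of $\delta_2$, then $F_0\le4\psi^3-c\ve^{-1}|w-w'|^2$ on $\mathcal L$.

\emph{Estimate of the nonlocal terms.} Let $G=(1-\ve\pa_x^2)^{-1}$. The Poisson equation and the first equation of \eqref{sys} give
\begin{align*}
(1-\ve\pa_x^2)\psi&=w_1+O(\ve|\psi|+\ve\psi^2),\\
(e^{\nu\phi}-\ve\pa_x^2)\theta&=\pa_xw_2+\tfrac\ve{2V^2}R_1-\bar\theta e^{\nu\bar\phi}(e^{\nu\psi}-1).
\end{align*}
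In particular $\|\theta\|_\omega\lesssim\|D^{1/2}\|_\omega+\ve\mu$. So $\int\omega\psi\theta_x$ equals $-\int\omega\psi_x\theta$ up to a negligible term.

The set $\mathcal L$ has measure $O(\ve^2)$, and the kernels of $\ve^{-1/2}G$ and $\pa_xG$ have $L^2$ norm $O(\ve^{-3/4})$. Thus these operators send $w-w'$ to functions of weighted norm $O(\ve^{3/4})\|D^{1/2}\|_\omega$. Their commutators with $\omega^{1/2}$ have norm $O(1/A)$ from $L^2(\omega)$ to $L^2$, since $[G,\omega^{1/2}]=\ve G[\pa_x^2,\omega^{1/2}]G$. With $z=\omega^{1/2}w'$ we may therefore replace $\omega^{1/2}\psi$ by $Gz_1$, $\omega^{1/2}\psi_x$ by $\pa_xGz_1$, and $\omega^{1/2}\theta$ by $\pa_xGz_2$. Up to negligible terms,
\begin{equation}\label{fl1}
\int\omega F\le4\int\omega p^3-\frac c\ve\|w-w'\|_\omega^2-\mathcal D,\qquad
\mathcal D=\mathcal D_0-\frac{C_K\delta_2}\ve\|z-Gz_1\one\|^2,
\end{equation}
where
\[
\mathcal D_0=\int\frac{K(z_2-z_1)^2+(z_2-Gz_1)^2}\ve+(\pa_xGz_1)^2+2\,\pa_xGz_1\,\pa_xGz_2 .
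\]

\emph{Estimate of $\mathcal D$.} Let $\lambda=(1+\ve\xi^2)^{-1}$ be the symbol of $G$. Completing the square,
\[
\mathcal D_0=\int\frac{V^2}\ve\Big|\hat z_2-\frac{K+\lambda^2}{V^2}\hat z_1\Big|^2+\lambda\xi^2B(\lambda)|\hat z_1|^2\,d\xi,
\]
where $B(\lambda)=V^{-2}(K(1+2\lambda)+\lambda+\lambda^2+\lambda^3)$. Note that $B\ge K/V^2$ and $B(1)=3$. The symbol of $\ve^{-1}\|z-Gz_1\one\|^2$ is at most a constant times the sum of the first term above and $\lambda\xi^2(1-\lambda)|\hat z_1|^2$. For small $\delta_2$ we obtain
\[
\mathcal D\ge c\big(\ve^{-1}\|z-Gz_1\one\|^2+\|\pa_xGz_1\|^2\big),\qquad
\mathcal D\ge(3-o(1))\|\Lambda\pa_xGz_1\|^2 .
\]
For the second bound, note that $\lambda\to1$ on $|\xi|\le\ve^{-3/8}$, while the symbol of $\Lambda$ tends to zero elsewhere. By \eqref{el2}, $\|\Lambda\pa_xGz_1\|^2-\int\omega p_x^2$ is negligible. In \eqref{fl1} use the first bound for $\frac\eta4\mathcal D$ and the second for $(1-\frac\eta4)\mathcal D$. Finally add $\eta\int\omega(p^2-\psi^2)$, which is negligible.
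\end{proof}

\subsection{Profiles and the KdV limit}
We use three known facts. First, \eqref{kdv} is globally well posed in $L^2$ \cite{Bou}, and its flow preserves $\|q\|$ and the $\kappa_j$. Second, distributional solutions in $L^\infty(0,T;L^2)$ are determined by their data \cite{Zhou,MoV}. Third, the trace formulas \cite{ZF} give, by density,
\begin{equation}\label{trace}
\frac{16}3\sum_j\kappa_j(q)^3\le\|q\|^2,\qquad\int q^3\le\frac12\int q_x^2\quad\text{if }q\in H^1,\ \kappa_1(q)=0 .
\end{equation}
We also record that $\int Q_k^2=\frac{16}3k^3$, $\int Q_k^3=\frac{128}{15}k^5$ and $\int(Q_k')^2=\frac{64}{15}k^5$.

The norm $\|f\|_*=\|f\sech x\|_{H^{-1}}$ induces the weak topology on bounded subsets of $L^2$. A \emph{profile} of a bounded sequence $q^\ve$ is a weak limit of translates $q^\ve(y^\ve+\cdot)$ along a subsequence. Consider an at most countable family of mutually diverging centers $y_i^\ve$ with $q^\ve(y_i^\ve+\cdot)\rightharpoonup q^i$. It is \emph{complete} if every profile at centers diverging from all the $y_i^\ve$ vanishes.

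\begin{lemma}\label{prof}
A bounded sequence in $L^2$ has a complete family along a subsequence. For any complete family, $\sum\|q^i\|^2\le\limsup\|q^\ve\|^2$, and $\kappa_j(q^\ve)$ converges to the $j$th largest of the numbers $\kappa_l(q^i)$, counted with multiplicity. For $\kappa>0$, the sum of the squares of the normalized eigenfunctions of $q^\ve$ with $\kappa_j\to\kappa$ differs by $o(1)$ in $L^1$ from the corresponding sum for the potentials $q^i(\cdot-y_i^\ve)$.
\end{lemma}
\begin{proof}
Choose centers successively, each diverging from the previous ones and giving a profile of at least half the largest possible norm. The bound on $\sum\|q^i\|^2$ follows from weak lower semicontinuity. It implies that the diagonal subsequence is complete.

For a complete family, $r^\ve=q^\ve-\sum_{i\le i_0}q^i(\cdot-y_i^\ve)$ has $\limsup\sup_y\|r^\ve(y+\cdot)\|_*$ as small as we wish if $i_0$ is large. A partition of unity gives
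\[
\Big|\int r^\ve f^2\Big|\lesssim\sup_y\|r^\ve(y+\cdot)\|_*\|f\|_{H^1}^2 .
\]
So we are reduced to finitely many receding wells. For these the convergence of the eigenvalues follows from the min-max principle and the IMS localization formula. The translated eigenfunctions of the $q^i$ with eigenvalue $-\kappa^2$ are asymptotically orthonormal approximate eigenfunctions of $q^\ve$. Their number is the dimension of the spectral subspace, and this gives the last assertion.
\end{proof}

\begin{proposition}\label{lim}
Consider a sequence of solutions, and let $q(t_\ve,y_\ve+\cdot)\rightharpoonup q^*$. Then $q(t_\ve+t,y_\ve+\cdot)$ converges weakly to the solution of \eqref{kdv} with data $q^*$, uniformly for bounded $t\ge-t_\ve$. Consequently a family that is complete at time $t_\ve$ is complete at times $t_\ve+t$, and for every $T$,
\begin{equation}\label{short}
\sup_{|t-t'|\le T}\sup_j|\kappa_j(t)-\kappa_j(t')|\to0 .
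\end{equation}
\end{proposition}
\begin{proof}
Take $N=0$ and a fixed large $A$. By \eqref{rel}, Proposition \ref{flux} and the Gagliardo-Nirenberg inequality, $\frac d{dt}\int\Omega e+c\int\omega D\le C$. Hence the integral of $D$ over any unit square of space-time is bounded. By \eqref{el2} and Lemma \ref{peq}, the translates of $p$ are bounded in $L^\infty L^2\cap L^2_{loc}H^1_{loc}$, with time derivatives bounded in $L^2_{loc}H^{-2}_{loc}$. A subsequence converges strongly in $L^2_{loc}$, and weakly in $L^2$ locally uniformly in time. The limit solves \eqref{kdv} and is identified by uniqueness. Since $p-q\to0$ in $H^{-1}$, the first assertion follows. The others follow from Lemma \ref{prof} and the bound $\kappa_j\lesssim j^{-1/3}$.
\end{proof}

For fixed $\ve$ the map $t\mapsto q(t)$ is Lipschitz in $H^{-1}$, so each $\kappa_j(t)$ is continuous.

\section{Emergence of solitons}

\subsection{Ground states}
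Let $f_k=(k/2)^{1/2}\sech kx$ be the normalized ground state of $Q_k$. Thus $Q_k=4kf_k^2$.

\begin{lemma}\label{gs}
Let $\|q\|\le C_0$, $\kappa=\kappa_1(q)$ and $\kappa-\kappa_2(q)\ge1/C_0$. Let $f>0$ be the normalized ground state, $v=f_x/f$ and $X=\int xf^2$. The following hold with constants depending on $C_0$.
\par 1) $\|v_x\|+\|v+\kappa\sgn(x-X)\|\lesssim1$, and hence
\[
\log f=-\kappa|x-X|+O(1+|x-X|^{1/2}).
\]
\par 2) Let $q=Q_k+\varrho$ with $k+k^{-1}+|X|\lesssim1$, and put $\alpha=\|\varrho f_k^{1/2}\|$. Then
\begin{gather*}
|\kappa-k|+\|f-f_k\|_{H^2}\lesssim\alpha,\\
\frac{16}3(\kappa^3-k^3)=2\int Q_k\varrho+O(\alpha^2),\qquad X=\int\zeta_k\varrho+O(\alpha^{3/2}),
\end{gather*}
where $|\zeta_k|\lesssim f_k$ and $\int\zeta_kQ_k'=-1$.
\par 3) $\|q-Q_\kappa(\cdot-X)\|^2\lesssim\|q\|^2-\frac{16}3\kappa^3$.
\end{lemma}
\begin{proof}
By density we take $q$ in the Schwartz class. We have $q=\kappa^2-v^2-v_x$. The Darboux transform $\tilde q=\kappa^2-v^2+v_x$ satisfies
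\begin{equation}\label{darb}
q^2-\tilde q^2=-4(\kappa^2-v^2)v_x .
\end{equation}
Since $v(\pm\infty)=\mp\kappa$, we get $\|\tilde q\|^2=\|q\|^2-\frac{16}3\kappa^3$ and $\int v_x^2+(\kappa^2-v^2)^2\le\|q\|^2$.

\emph{Proof of 1).} The last bound shows that $v$ is bounded, that $|v|-\kappa$ is bounded in $L^2$, and that $|v|\ge\kappa/2$ outside a bounded number of unit intervals. Let $X_0$ be a maximum point of $f$. Suppose that $v\ge\kappa/2$ on $[y,y+L]$, where $y\ge X_0$. Then $f(y)\le e^{-\kappa L/2}f(y+L)\le e^{-\kappa L/2}f(X_0)$. For a cutoff $\chi$,
\[
\la(-\pa_x^2-q+\kappa^2)\chi f,\chi f\ra=\int\chi_x^2f^2 .
\]
Cutting $f$ near $y$ gives two functions with disjoint supports and Rayleigh quotients $-\kappa^2+O(e^{-\kappa L})$. The gap therefore bounds $L$. The same argument applies to the left of $X_0$. This proves 1) with $X_0$ in place of $X$, and then $|X-X_0|\lesssim1$.

\emph{Proof of 2).} We have $(-\pa_x^2-q+\kappa^2)f_k=(\kappa^2-k^2-\varrho)f_k$. Hence $(\kappa^2-k^2)\la f,f_k\ra=\int\varrho ff_k$, and $\la f,f_k\ra\gtrsim1$ by 1). The gap gives $\|f_k-\la f,f_k\ra f\|_{H^2}\lesssim\alpha$. The first two estimates follow.

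Let $H$ be the odd decaying solution of $(-\pa_x^2-Q_k+k^2)H=xf_k$. By the exponential decay of $f$,
\[
X=2\int xf_k(f-f_k)+O(\alpha^{3/2})=2\int H(\varrho+k^2-\kappa^2)f+O(\alpha^{3/2}).
\]
This is the third estimate, with $\zeta_k=2Hf_k$. Applied to small translates of $Q_k$, it gives $\int\zeta_kQ_k'=-1$.

\emph{Proof of 3).} Translate so that $X_0=0$. Put $v_0=-\kappa\tanh\kappa x$ and $z=v-v_0$. Then $z_x=\tilde q+(v+v_0)z$ and $z(0)=0$. By 1), the kernel that expresses $z$ in terms of $\tilde q$ is $O(e^{-\kappa|x-x'|})$. So $\|q-Q_\kappa\|\lesssim\|z\|_{H^1}\lesssim\|\tilde q\|$. By 2), also $|X|\lesssim\|\tilde q\|$.
\end{proof}

\subsection{The local structure at most times}
Fix a closed ball of $L^2$ that contains all the potentials under consideration. Let $\mathcal S$ consist of those of its elements that are solitons $Q_k(\cdot-y)$ or have $\kappa_1=0$. This set is weakly compact, because $\kappa_1$ is weakly lower semicontinuous. Define
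\[
\beta(q)=\sup_y\inf_{r\in\mathcal S}\|q(y+\cdot)-r\|_* .
\]
Thus $\beta(q^\ve)\to0$ if and only if every profile of $q^\ve$ lies in $\mathcal S$.

\begin{lemma}\label{emk}
Let $\Sigma\subset(0,\infty)$ have no positive accumulation point. Then $\frac1T\int_0^T\beta(q(t))\,dt\to0$ as $T\to\infty$, uniformly for solutions of \eqref{kdv} in the ball whose nonzero $\kappa_j$ lie in $\Sigma$.
\end{lemma}
\begin{proof}
Take a sequence of such solutions and a sequence $T\to\infty$. After extraction the $\kappa_j$ converge. The positive limits are distinct, since eigenvalues are simple and $\Sigma$ is discrete. By well-posedness we may replace the solutions by Schwartz solutions with the same limits.

Fix $\lambda>0$ different from all the limits, and let $L$ of them exceed $\lambda$. Put $q_0=q$, and let $q_j$ be the Darboux transform of $q_{j-1}$ for $1\le j\le L$. Then $q_j$ is a Schwartz solution of \eqref{kdv} with parameters $\kappa_{j+1},\kappa_{j+2},\dots$; see \cite{DT} and \eqref{mkdv} below. Lemma \ref{gs} applies uniformly to $q_{j-1}$. Denote by $v_j$ and $X_j$ the corresponding $v$ and $X$.

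\emph{Motion of $X_j$.} By the Lax equation, a ground state satisfies $f_t=q_xf-(2q+4\kappa^2)f_x$. Hence
\begin{equation}\label{mkdv}
(\pa_t+4\kappa^2\pa_x)\log f=q_x-2qv,\qquad v_t+v_{xxx}=6(v^2-\kappa^2)v_x .
\end{equation}
By Miura's identity, the second equation implies that both functions $\kappa^2-v^2\mp v_x$ solve \eqref{kdv}.

Let $\tau\ge1$ and $\Delta=X(t+\tau)-X(t)-4\kappa^2\tau$, and suppose for instance that $\Delta\ge0$. Average $\log f$ against a bump of mass one and width $\tau$ that moves with speed $4\kappa^2$ and is supported in $[X(t)-2\tau,X(t)-\tau]$ at time $t$. By \eqref{mkdv}, the average changes by $O(\tau^{1/2})$ in time $\tau$. By Lemma \ref{gs}, it changes by $-\kappa\Delta+O(\tau^{1/2}+\Delta^{1/2})$. For $\Delta<0$ use a bump on the right, and for $\tau<1$ use a bump of width one. We obtain
\begin{equation}\label{move}
|X_j(t+\tau)-X_j(t)-4\kappa_j^2\tau|\lesssim1+\tau^{1/2}.
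\end{equation}

\emph{Decay of $q_L$.} Let $f>0$ solve $f_{xx}=(\lambda^2-q_L)f$ and decay at $-\infty$. Write $f_x/f=\lambda+z$, so that $q_L=-z_x-z^2-2\lambda z$ and $z$ is a Schwartz function. The proof of Lemma \ref{gs}, 1) gives $\|z\|_{H^1}\lesssim1$. Indeed, if $f_x/f\le-\lambda/2$ on a long interval, then cutting $f$ at its right end forces $\kappa_1(q_L)$ to be close to $\lambda$. The function $\lambda+z$ solves the second equation of \eqref{mkdv} with $\kappa=\lambda$. Therefore
\[
(z^2)_t+\big((z^2)_{xx}-3z_x^2-3z^4-8\lambda z^3\big)_x=0,\qquad-3z^4-8\lambda z^3\le\tfrac{16}3\lambda^2z^2 .
\]
Multiply by $\Omega$, with $A$ large and with a center $Z(t)$ such that $\dot Z\ge6\lambda^2$. We get $\int_0^\infty\!\int\omega q_L^2\lesssim1$. If $\lim\kappa_l>2\lambda$, then by \eqref{move} a running time average of $X_l$ is such a center, and $|Z-X_l|\lesssim1$.

Consequently, outside a subset of $[0,T]$ of measure $o(T)$, the $X_j$ diverge from each other, and $q_L(X_l+\cdot)\rightharpoonup0$ whenever $\lim\kappa_l>2\lambda$.

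\emph{The profiles.} Take such times, and a profile $q_0^*$ of $q$ at centers $y$, with $\kappa_1(q_0^*)>2\lambda$. By Lemma \ref{prof}, $\kappa_1(q_0^*)=\kappa:=\lim\kappa_l$ for some $l\le L$. Let $q_j^*$ and $v_j^*$ be the limits of $q_j$ and $v_j$ at the same centers. For $j<l$, the operator $v_j^*-\pa_x$ maps an eigenfunction of $q^*_{j-1}$ with eigenvalue $-\kappa^2$ to a nonzero eigenfunction of $q_j^*$. So $q^*_{l-1}$ has this eigenvalue. By Lemma \ref{prof} and the gap, $y-X_l$ is bounded.

It follows that $q_L^*=0$. It also follows that $v_j^*$ has equal limits at $\pm\infty$ for $j\ne l$, while $v_l^*(\pm\infty)=\mp\kappa$. By \eqref{darb}, $\|q_0^*\|^2=\frac{16}3\kappa^3$. By Lemma \ref{gs}, 3), $q_0^*$ is a soliton.

Thus the upper limit of the averages of $\beta$ is at most the largest distance from $\{\kappa_1\le2\lambda\}$ to $\mathcal S$. By weak compactness this tends to zero with $\lambda$.
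\end{proof}

\begin{proposition}\label{em}
For every sequence of solutions,
\[
\lim_{T\to\infty}\limsup_{\ve\to0}\sup_{t\ge0}\frac1T\int_t^{t+T}\beta(q(\tau))\,d\tau=0 .
\]
\end{proposition}
\begin{proof}
Otherwise, along a subsequence, the average exceeds some $\eta>0$ on intervals whose lengths tend to infinity as slowly as we please. By \eqref{short} we may assume that each $\kappa_j(t)$ converges to a constant uniformly on them. Let $\Sigma$ be the set of positive limits.

For any fixed $T$ there are subintervals of length $T$ on which the average exceeds $\eta/2$. Take a complete family at their left ends. Its profiles evolve into solutions $q^i(t)$ of \eqref{kdv} with parameters in $\Sigma$. By Proposition \ref{lim} and Fatou's lemma,
\[
\frac\eta2\le\frac1T\int_0^T\sup_i\beta(q^i(t))\,dt\le\frac\eta4+\sum_{\|q^i\|\ge\eta/4}\frac1T\int_0^T\beta(q^i(t))\,dt .
\]
The sum has $O(\eta^{-2})$ terms. For large $T$ this contradicts Lemma \ref{emk}.
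\end{proof}

\section{Uniform energy estimates: unbounded time intervals}
Fix $N\ge0$, numbers $\kappa_1^*\ge\dots\ge\kappa_N^*>\kappa'>0$, and $\sigma_0$ with $4\kappa'^2<\sigma_0<4(\kappa_N^*)^2$. For $N=0$ the conditions involving $\kappa_N^*$ are omitted. A \emph{cluster} is a maximal set of indices with equal $\kappa_j^*$. Let $\gamma>0$ be small in terms of these numbers. In this section we consider a sequence of solutions and closed intervals $I$, possibly unbounded, on which
\begin{equation}\label{H}
\begin{gathered}
|\kappa_j(t)-\kappa_j^*|\le\gamma\quad(j\le N),\qquad\kappa_{N+1}(t)\le\kappa',\\
\sup_I|\kappa_j-\kappa_l|\to0\quad\text{if $j,l$ lie in one cluster}.
\end{gathered}
\end{equation}

\begin{proposition}\label{core}
If \eqref{H} holds, then $\osc_I\kappa_j\to0$ for $j\le N$.
\end{proposition}

The proof occupies the rest of the section. The intermediate estimates are used again in Section 5.

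\subsection{Reduction to separated waves}
For a cluster with $L$ elements, take the sum of the squares of its normalized eigenfunctions. Let $Y_j(t)$, for $j$ in the cluster, be the points that have mass $\frac12,\frac32,\dots,L-\frac12$ to their right.

Eigenvalues of a profile are simple. So by Lemma \ref{prof} the points $Y_j$ of one cluster diverge from each other, uniformly on $I$. Each profile at $Y_j(t)$ has the eigenvalue $-\lim\kappa_j(t)^2$, and the square of its eigenfunction has median zero. By Proposition \ref{lim}, the increments of $Y_j$ over bounded times converge to those of this median under the KdV flow. Hence they are uniformly bounded. If $\beta(q(t))\to0$, the profile is a soliton, and $Y_j(t+1)-Y_j(t)=4\kappa_j(t)^2+o(1)$. Integrate this increment in $t$ and use Proposition \ref{em}. For every $\eta>0$ and small $\ve$ we get
\begin{equation}\label{track}
\Big|Y_j(t')-Y_j(t)-\int_t^{t'}4\kappa_j^2\Big|\le\eta(t'-t)+C_\eta,\qquad t<t'\text{ in }I .
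\end{equation}
In particular, for $j,l$ in different clusters and $r\ge1$,
\begin{equation}\label{pass}
\{t\in I:|Y_j-Y_l|\le r\}\ \text{ lies in an interval of length }O(r).
\end{equation}

We now let $A=A(\ve)\to\infty$ so slowly that $A^2\ve^{1/4}\to0$, that the points of each cluster are always $A^2$ apart, and that \eqref{short} holds with $T=A^3$. Remove from $I$ the intervals \eqref{pass} with $r=A^2$. The $\kappa_j$ change by $o(1)$ on them. What remains is a bounded number of \emph{separated intervals} $I'$, on which all the $Y_j$ are $A^2$ apart. From now on we work on one of these.

By Lemma \ref{prof}, a profile at $Y_j$ has $\kappa_1=\lim\kappa_j(t)$ and $\kappa_2\le\kappa'$. A profile at centers diverging from all the $Y_j$ has $\kappa_1\le\kappa'$. We put $\delta=\ve^{1/4}+e^{-cA}$ with a small fixed $c>0$, so that $A\delta\to0$.

\subsection{Modulation}
Let $\chi\in C_c^\infty(-2,2)$ satisfy $0\le\chi\le1$, with $\chi=1$ on $[-1,1]$. Given parameters $k_j$ and $X_j$, we use the notation of Section 2.1 and put
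\[
\varrho_j(y)=\chi(y/A)\,p(X_j+y),\qquad W_j=Q_{k_j}+\varrho_j,\qquad h_j=E'(S^j).
\]
By Lemma \ref{wave},
\begin{equation}\label{hq}
\la h_j,w\ra=2\int Q_{k_j}\varrho_j+O(\delta a^{1/2}).
\end{equation}
Let $f^j$ be the normalized ground state of $W_j$. We impose
\begin{equation}\label{mod}
\int y(f^j)^2dy=0,\qquad
\frac{16}3\big(\kappa_1(W_j)^3-k_j^3\big)=2\int Q_{k_j}\varrho_j-\la h_j,w\ra .
\end{equation}
The second condition says that $k_j$ is close to $\kappa_1(W_j)$. To first order in $w$ it is the exact orthogonality condition $\la h_j,w\ra=0$.

To solve \eqref{mod}, consider the box $|k_j-\kappa_j(t)|\le\gamma$, $|X_j-Y_j(t)|\le C_1$. On it, $W_j=\chi(y/A)(\Lambda q)(X_j+y)+o(1)$. The profiles of $W_j$ are those of $q$ multiplied by constants in $[0,1]$, and such a factor cannot increase $\kappa_1$. Hence $\kappa_1(W_j)=\kappa_j(t)+o(1)$ and $\kappa_2(W_j)\le\kappa'+o(1)$. So Lemma \ref{gs} applies uniformly.

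Moreover $\pa_{X_j}W_j=\pa_yW_j+o(1)$ in $L^2$, and all other parameter derivatives of $W_j$ are $o(1)$. The right side of the second condition is $o(1)$ in $C^1$. Thus \eqref{mod} is a $C^1$-small perturbation of the system $X_j=Z_j$, $k_j^3=\kappa_j(t)^3$, where $|Z_j-Y_j|$ is bounded independently of $C_1$. For large $C_1$ it has a unique solution in the box. This solution is locally Lipschitz in $t$, and $k_j=\kappa_j(t)+o(1)$.

Define
\[
b=\sum_j\int\sech\Big(\frac{x-X_j}A\Big)D\,dx,\qquad
s=\sum_{j\ne l}\exp\Big(-\frac32\min(\kappa_j^*,\kappa_l^*)|X_j-X_l|\Big).
\]
Then $a\lesssim\min(1,b)$. Taking $k_*=\kappa_N^*/2$, we have $|\cI_x|\lesssim\delta s\Gamma^2$ by \eqref{pair}. Finally put
\[
\mathcal M_j=\dot k_j\pa_kQ_{k_j}-(\dot X_j-4k_j^2)Q_{k_j}',\qquad
\mathcal B_j=6\int Q_{k_j}'\varrho_j^2+2\int\mathcal M_j\varrho_j .
\]

\begin{lemma}\label{modl}
On $I'$,
\begin{gather}
\mu\lesssim a^{1/2}+\delta(b^{1/2}+s),\qquad|\dot k_j|\lesssim\delta(b^{1/2}+s),\qquad|\la h_j,w\ra|\lesssim a,\label{m1}\\
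\Big|\frac d{dt}\la h_j,w\ra-\mathcal B_j\Big|+|\la h_j,R\ra|\lesssim\delta(b+s^2),\label{m2}\\
\la h_j,w\ra\ge-(1-c)\int_{|x-X_j|\le3A}e-o(1)\int e .\label{m3}
\end{gather}
\end{lemma}
\begin{proof}
We drop the index $j$, and write $\kappa=\kappa_1(W)$ and $\Theta=\delta(b^{1/2}+s+\mu)$. The bound $|\la h,w\ra|\lesssim a$ follows from \eqref{mod} and Lemma \ref{gs}, 2). Define $\mathcal E$ by
\[
W_t-\dot XW_y+(W_{yy}+3W^2)_y=\mathcal E .
\]
By \eqref{p},
\[
\mathcal E=\mathcal M+\chi(y/A)\big[g-\tfrac12\Lambda(R_1+R_2)-6((\bar q-Q_k)p)_y\big]+\text{cutoff terms}.
\]
The cutoff terms are supported in $A\le|y|\le2A$, and they are $O(b^{1/2}+\mu)$ in $H^{-2}$ of each unit interval. By \eqref{R} and Lemma \ref{wave}, $\mathcal M$ cancels the leading part of the term with $R$. Therefore
\begin{equation}\label{err}
\|\mathcal E\sech(k_*y/100)\|_{H^{-2}}\lesssim\Theta .
\end{equation}

\emph{Estimate of $\dot X$.} Along the KdV vector field, $\kappa$ is constant. By the Lax equation, the mean of $f^2$ moves along it with velocity $\int6Wf^2-12f_y^2=6\kappa^2-6\|f_y\|^2$. This velocity equals $4k^2$ when $W=Q_k$. Differentiating the first condition in \eqref{mod} gives
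\[
\dot X=6\kappa^2-6\|f_y\|^2+2\int\mathcal Ef\,(-\pa_y^2-W+\kappa^2)^{-1}(yf).
\]
By Lemma \ref{gs} and \eqref{err}, $|\dot X-4k^2|\lesssim a^{1/2}+\Theta$.

\emph{The derivative of $\la h,w\ra$ from the constraint.} The second condition reads $\la h,w\ra=2\int Q_kW-\|Q_k\|^2-\frac{16}3\kappa^3$. We have $\frac d{dt}\kappa^2=\int f^2\mathcal E$. Using $Q_k''+3Q_k^2=4k^2Q_k$, we find
\begin{equation}\label{d1}
\frac d{dt}\la h,w\ra=\mathcal B+8\int(kf_k^2-\kappa f^2)\mathcal E=\mathcal B+O(a^{1/2}\Theta).
\end{equation}
The last step uses Lemma \ref{gs} and $f^2-f_k^2=(f-f_k)(f+f_k)$.

\emph{The derivative of $\la h,w\ra$ from the system.} For smooth $U$, conservation of energy and translation invariance give $\la E'(U),(\cF(U)-4k^2U)_x\ra=0$. Differentiate this identity at $U=S^j$, where $\cF(U)=4k^2U$. We get $\la h_x,\cF'(S^j)w-4k^2w\ra=0$ for all $w$. Hence
\begin{align*}
\frac d{dt}\la h,w\ra={}&-\la h,R\ra+\la\dot k\pa_kh-(\dot X-4k^2)h_x,w\ra\\
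&+\la h_x,(\cF'(\bar U)-\cF'(S^j))w\ra+\la h_x,\cF(U)-\cF(\bar U)-\cF'(\bar U)w\ra .
\end{align*}
The second term is $2\int\mathcal M\varrho+O(\delta\mu a^{1/2})$. The singular part of $\cF$ is linear, so it drops out of the last two terms. In the third term we move all derivatives off $w$. The resulting test function is bounded by products of two different waves, so this term is $O(\delta sa^{1/2})$. In the fourth term, the Taylor remainder has first component zero and second component
\[
6n(u-\bar u)^2-\nu\psi_x^2+2\tilde\psi_{xx}-2\nu\bar\phi_x\tilde\psi_x,\qquad
(e^{\nu\bar\phi}-\ve\pa_x^2)\tilde\psi=O(\ve\psi^2).
\]
Integrate by parts in the terms with $\tilde\psi$, and use \eqref{el1} and \eqref{el2}. The fourth term is then $6\int Q_k'\varrho^2+O(\delta a^{1/2}b^{1/2})$. Comparison with \eqref{d1} shows that $\mathcal B$ cancels:
\[
\la h,R\ra=O(a^{1/2}\Theta).
\]
On the other hand, \eqref{R} gives $\la h,R\ra=(16k^2+O(\ve))\dot k+O(\delta(s+\mu))$. So $|\dot k|\lesssim\Theta$. Summing over $j$ and absorbing $\delta\mu$, we obtain \eqref{m1} and \eqref{m2}.

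\emph{Proof of \eqref{m3}.} By \eqref{hq} and \eqref{mod}, $|\kappa-k|\lesssim\delta a^{1/2}$. By Lemma \ref{gs}, 3),
\[
\la h,w\ra=\|W\|^2-\tfrac{16}3\kappa^3-\|\varrho\|^2\ge-(1-c)\|\varrho\|^2-C\delta^2a .
\]
Let $w'$ equal $w$ where $|w|\le\ve^{-1/2}$, and zero elsewhere. Then $\|\Lambda(w-w')\|\lesssim\ve^{-1/8}\|w-w'\|_{L^1}=o(\|w\|)$. The Poisson equation gives $\|\Lambda(w_1-\psi)\|=o(\|w\|)$. Thus, up to $o(\|w\|)$,
\[
p=\Lambda\Big(\frac{w_2'}2+\frac{Kw_1'+\psi}{2V^2}\Big).
\]
The function in parentheses is a convex combination, so its square is at most $(1+o(1))e$. This gives \eqref{m3}.
\end{proof}

The next lemma collects what we need from Section 3.

\begin{lemma}\label{soft}
1) If $t\in I'$ and $\beta(q(t))\to0$, then every profile of $p(t)$ lies in $\mathcal S$ and has $\kappa_1\le\kappa'$. The profiles at the points $X_j$ vanish.
\par 2) For every $c_0>0$ there is $c_1>0$ with the following property. For every $T$ and small $\ve$, if $t,t'\in I'$, $|t-t'|\le T$ and $\|p(t,y+\cdot)\|_*\ge c_0$, then
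\[
\int\sech\Big(\frac{x-y}A\Big)D(t',x)\,dx\ge c_1 .
\]
\end{lemma}
\begin{proof}
At centers diverging from all the $X_j$, the profiles of $p$ and $q$ agree. Their norm is conserved over bounded times, by Proposition \ref{lim}.

At $X_j$ the profiles satisfy $p^*=q^*-Q_k$, where $k=\kappa_1(q^*)$ and the ground state of $q^*$ has mean zero. So $p^*=0$ if $q^*\in\mathcal S$. This proves 1). In general, Lemma \ref{gs}, 3) gives
\[
\|p^*\|^2\lesssim\|q^*\|^2-\|Q_k\|^2\lesssim\|p^*\|,
\]
and the middle term is conserved. In both cases the profile of $p(t')$ at $y$ has norm bounded below in terms of $c_0$ alone. Since $A\to\infty$, 2) follows by weak lower semicontinuity.
\end{proof}

\subsection{Local decay near the waves}
\begin{lemma}\label{lin}
Let $r\in L^2(0,T;H^1)$ and $\alpha\in L^2(0,T)$ satisfy
\[
r_t+(r_{yy}-4k^2r+6Q_kr)_y=\alpha(t)Q_k',\qquad\int Q_kr=\int\zeta_kr=0,
\]
where $k\in[k_*,k^*]$. Then
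\[
\int_0^T\!\!\int\sech(k_*y/100)\,r^2\lesssim\frac1T\int_0^T\|r\|^2 .
\]
\end{lemma}
\begin{proof}
Let $v_0=-k\tanh ky$ and $M_\pm=\mp\pa_y-2v_0$. Since $\int f_k^2r=0$, the function $z=-f_k^{-2}\int_{-\infty}^yf_k^2r$ solves $M_+z=r$, and $\|z\|_{H^1}\lesssim\|r\|$. Linearize Miura's identities at the solution $v_0(x-4k^2t)$ of \eqref{mkdv}. If $\mathcal A$ denotes the linearized operator of that equation, we obtain
\begin{align*}
M_+\mathcal A&=(\pa_t+\pa_y^3-4k^2\pa_y+6\pa_yQ_k)M_+,\\
M_-\mathcal A&=(\pa_t+\pa_y^3-4k^2\pa_y)M_- .
\end{align*}
Here $\pa_yQ_k$ is a composition of operators. Moreover $M_+v_0'=Q_k'$ and $M_-v_0'=0$. The kernel of $M_+$ is spanned by $\cosh^2ky$, which is not tempered. Therefore $\mathcal Az=\alpha v_0'$, and $\tilde r=M_-z$ solves $\tilde r_t+\tilde r_{yyy}-4k^2\tilde r_y=0$.

The norm $\|\tilde r\|$ is constant, so $\|\tilde r\|^2\lesssim T^{-1}\int_0^T\|r\|^2$. The group velocity is at least $4k^2$ in modulus, so Plancherel's theorem in $t$ gives $\sup_y\int|\tilde r|^2dt\lesssim\|\tilde r\|^2$. Finally,
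\[
z(y)=z(0)\sech^2ky+\int_0^y\frac{f_k(y)^2}{f_k(y')^2}\,\tilde r(y')\,dy' .
\]
Thus $r$ is a multiple of $Q_k'$ plus a function controlled by $\tilde r$ in the weighted norm. The condition $\int\zeta_kr=0$ controls the multiple.
\end{proof}

\begin{lemma}\label{dec}
For every $\vartheta>0$ there is $T$ such that, for small $\ve$ and every interval $J\subset I'$ of length $T$,
\begin{equation}\label{decay}
\int_Ja\le\vartheta\int_J(b+s^2).
\end{equation}
\end{lemma}
\begin{proof}
Let $a_*=\sum_j\|p(X_j+\cdot)\|_*^2$. By \eqref{el1}, \eqref{el2} and Rellich's theorem,
\begin{equation}\label{ehr}
a\le\tfrac\vartheta2b+C_\vartheta a_*
\end{equation}
for small $\ve$.

\emph{Small remainders.} We claim that for a large $T_1$ there is $\eta_1>0$ such that, for small $\ve$, \eqref{decay} holds whenever $|J|=T_1$ and $\sup_Ja_*\le\eta_1$. Otherwise it fails along a subsequence with $\sup_Ja_*\to0$. By \eqref{ehr}, $B^2:=\int_J(b+s^2)$ tends to zero.

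The functions $B^{-1}p(t,X_j(t)+\cdot)$ are bounded in $L^2(J;H^1_{loc})$. By \eqref{p} and \eqref{m1}, their time derivatives are bounded in $L^1(J;H^{-2}_{loc})$. After a time translation and an extraction, they converge strongly in $L^2_{loc}$ to functions $r_j$. Since $A\to\infty$, we have $\int_J\|r_j\|_{H^1}^2\lesssim1$.

The quadratic terms, and the terms with $g$, $\cI$ and $\dot k_j$, disappear in the limit. So $r_j$ solves the equation of Lemma \ref{lin}. The two orthogonality conditions follow from \eqref{hq}, \eqref{mod}, \eqref{m1} and Lemma \ref{gs}, 2). The weight $\Gamma$ decays faster than the weight in $b$. Hence
\[
\vartheta\le\lim B^{-2}\int_Ja=\sum_j\iint\sech(k_*y/100)r_j^2\lesssim\frac1{T_1}.
\]
This is false for large $T_1$.

\emph{Large remainders.} Let $T$ be a multiple of $T_1$, and let $|J|=T$. If $\sup_Ja_*\le\eta_1$, we are done. Otherwise Lemma \ref{soft}, 2) gives $b\ge\eta_2$ on all of $J$, with $\eta_2>0$ independent of $T$. By Lemma \ref{soft}, 1) and Proposition \ref{em}, we have $C_\vartheta\int_Ja_*\le\frac\vartheta2\eta_2T$ for large $T$ and small $\ve$. Now \eqref{ehr} gives \eqref{decay}.
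\end{proof}

\subsection{The weighted energy estimate}
Let the center $Z(t)$ of $\omega$ be either one of the $X_l(t)$ or a line $x_0+\sigma_0t$. In both cases $\dot Z\ge\sigma_0-\mu$. Put
\[
\mathcal V=\int\Omega e+\sum_j\Omega(X_j)\la h_j,w\ra .
\]

\begin{proposition}\label{vir}
There is $c>0$, and for every $\vartheta>0$ there is $T$, such that for small $\ve$
\begin{multline*}
\mathcal V(t_2)-\mathcal V(t_1)+c\int_{t_1}^{t_2}\!\!\int\omega D\\
\le\vartheta\int_{t_1}^{t_2}(b+s^2)+C\int_{t_1}^{\min(t_2,t_1+T)}\Big(a+\int\omega e\Big).
\end{multline*}
This holds for almost every $t_1\in I'$ and all $t_2>t_1$ in $I'$, uniformly in $x_0$.
\end{proposition}
\begin{proof}
We multiply \eqref{rel} by $\Omega$.

\emph{Estimate of $\int\Omega\mathcal P$.} By \eqref{R}, \eqref{el1} and Lemma \ref{wave},
\[
\mathcal P=-6\bar q_x\psi^2+\frac3{V^2}(\bar q\psi^2)_x-2\psi\sum_j\mathcal M_j(x-X_j)+O\big(\delta\Gamma^2(D+\mu^2+s^2)\big).
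\]
Integrate the second term by parts, and use $|\Omega(x)-\Omega(X_j)|\le|x-X_j|$ in the first and third. With \eqref{el2} and \eqref{m1} we get
\[
\int\Omega\mathcal P=-\sum_j\Omega(X_j)\mathcal B_j+O\big(a+A\delta(b+s^2)\big).
\]
The terms $\Omega(X_j)\mathcal B_j$ carry a factor $A$. By \eqref{m2} they are cancelled by the derivative of the sum in $\mathcal V$. Also $|\frac d{dt}\Omega(X_j)|\lesssim1+\mu$, and $\mu\int\omega e\lesssim\mu(\int\omega D)^{1/2}$. Fix $\eta\in(0,1)$ with $(4+\eta)\kappa'^2<\sigma_0-\eta$. Proposition \ref{flux}, \eqref{el1}, \eqref{el2} and \eqref{m1} now give
\begin{equation}\label{v1}
\frac{d\mathcal V}{dt}+2c\int\omega D\le\mathcal G+Ca+CA\delta(b+s^2),
\end{equation}
where
\[
\mathcal G=\int\omega\,\mathfrak g(p),\qquad\mathfrak g(p)=4p^3-(3-\eta)p_x^2-(\sigma_0-\eta)p^2 .
\]

\emph{Control of $\mathcal G$ at all times.} On $[i,i+1]$, $i\in\mathbb Z$, interpolation gives
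\[
\int_i^{i+1}|p|^3\lesssim\|p(i+\cdot)\|_*\|p\|_{H^1(i,i+1)}^2 .
\]
So this interval contributes a nonpositive amount to $\mathcal G$ unless $\|p(i+\cdot)\|_*\ge c_0$, for a fixed $c_0>0$. In the latter case call $i$ a \emph{peak}. The number of peaks is bounded. By the Gagliardo-Nirenberg inequality, a peak contributes at most $C\omega(i)\int_i^{i+1}p^2$. Thus $\mathcal G\le C\int\omega e$ and $\mathcal G\le C\sum_{\rm peaks}\omega(i)$.

Note that $\omega(x)\ge\frac12\omega(i)\sech\frac{x-i}A$, and that $Z$ moves by $o(A)$ in bounded time. By Lemma \ref{soft}, 2), for every $T$ and small $\ve$,
\begin{equation}\label{v2}
\mathcal G(t)\le C\Big(\int\omega D\Big)(t')\qquad\text{if }|t-t'|\le T,
\end{equation}
with $C$ independent of $T$.

\emph{Control of $\mathcal G$ at most times.} We claim that there is $\beta_0>0$ such that, for small $\ve$, $\mathcal G(t)\le0$ whenever $\beta(q(t))\le\beta_0$. If not, $\mathcal G>0$ along a subsequence with $\beta\to0$. After extraction, the peaks stay within a bounded distance of finitely many mutually diverging centers $y$. At each of these, $p$ has a nonzero profile $p^*$.

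By Lemma \ref{soft}, 1), $p^*$ has no bound states, or it is a soliton with $k\le\kappa'$. In the first case $\int\mathfrak g(p^*)<0$ by \eqref{trace}; the integral is $-\infty$ if $p^*\notin H^1$. In the second case
\[
\int\mathfrak g(Q_k)=\big((4+\tfrac45\eta)k^2-\sigma_0+\eta\big)\|Q_k\|^2<0 .
\]
Now $\omega(y+\cdot)/\omega(y)\to1$ locally uniformly. By weak upper semicontinuity, a large fixed neighborhood of each center contributes a negative amount to $\mathcal G$ for small $\ve$. The rest of the line contains no peak. This proves the claim.

By the claim, \eqref{v2} and Proposition \ref{em}, we have $\int_J\mathcal G\le c\int_J\int\omega D$ on all intervals $J\subset I'$ of a large fixed length. Choose this length $T$ to be a multiple of the one in Lemma \ref{dec}. Divide $[t_1,t_2]$ into intervals of length $T$, preceded by one shorter interval. Integrate \eqref{v1}, and use Lemma \ref{dec} and $A\delta\to0$. Every $t_2$ is allowed, by weak lower semicontinuity of $\int\Omega e$.
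\end{proof}

Take $Z=X_l$, sum over $l$, and choose $\vartheta$ small. Since $|\mathcal V|\lesssim A\|w\|^2$, we obtain for every bounded interval $J\subset I'$
\begin{equation}\label{b}
\int_Jb\lesssim A\sup_J\|w\|^2+\int_Js^2 .
\end{equation}

\subsection{Control of the interaction}
Let $s_1$ be the part of $s$ that comes from pairs in different clusters. By \eqref{pass}, $\int_{I'}s_1\to0$. Within a cluster the waves may stay together for a long time, and we use their repulsion.

\begin{lemma}\label{rep}
Label a cluster with value $\kappa^*$ so that $X_1>\dots>X_L$, and put $\bar U_i=S^1+\dots+S^i$. Then
\[
\frac d{dt}E(\bar U_i)\ge ce^{-2.1\kappa^*(X_i-X_{i+1})}-C(\delta b+s^2+s_1)\qquad(i<L),
\]
and $|\frac d{dt}E(\bar U_L)|\lesssim\delta b+s^2+s_1$.
\end{lemma}
\begin{proof}
Let $R^i$ and $\cI^i$ be the residual and the interaction of $\bar U_i$. We have $\frac d{dt}E(\bar U_i)=\la E'(\bar U_i),R^i\ra$, and $E'(\bar U_i)=\sum_{j\le i}h_j+O(\delta s)$ in $L^2$. Compare $R^i$ with $R$, and use \eqref{m1} and \eqref{m2}. This gives
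\[
\frac d{dt}E(\bar U_i)=\sum_{j\le i}\la\pa_xh_j,\cI-\cI^i\ra+O(\delta(b+s^2)).
\]
Write $q^j=q_{k_j}(\cdot-X_j)$. Apply \eqref{pair} to $\bar U_i$ and $\bar U-\bar U_i$, and then within $\bar U-\bar U_i$. The sum splits into terms bounded by integrals $\int q^jq^lq^{l'}$, where $j\le i$, $l\ne l'$, and $l'\notin\{1,\dots,i\}$.

A term involving another cluster is $O(s_1)$. A term whose three centers span at least two gaps of the cluster is $O(s^2)$, by Lemma \ref{wave}. For $i=L$ there is no other term. For $i<L$ the only other term is
\[
-6\int(q^i)^2\pa_xq^{i+1}+O(\ve)\int(q^i)^2q^{i+1}.
\]
The region $x\le X_{i+1}+1$ contributes $O(s^2)$. On its complement $-\pa_xq^{i+1}\gtrsim q^{i+1}$. The lower bound on $q_k$ in Lemma \ref{wave} completes the proof.
\end{proof}

\begin{proof}[\textbf{Proof of Proposition \ref{core}}]
Let $\Pi$ be the sum of the exponentials in Lemma \ref{rep}, over all gaps of all clusters. Then $s^2\lesssim\delta\Pi+s_1$. The energies $E(\bar U_i)$ are bounded, so Lemma \ref{rep} gives $\int_J\Pi\lesssim1+\delta\int_Jb$ on bounded intervals $J\subset I'$. Combine this with \eqref{b} and let $J$ increase to $I'$. We get
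\begin{equation}\label{final}
\int_{I'}b\lesssim A,\qquad\int_{I'}s^2\to0 .
\end{equation}
Since $A\delta\to0$, Lemma \ref{rep} shows that $E(\bar U_L)$ has oscillation $o(1)$ on $I'$. For each $j$ in the cluster, $E(\bar U_L)=\frac{16}3L\kappa_j(t)^3+o(1)$ by \eqref{H}. It remains to add the contributions of the separated intervals and of the removed ones, whose number is bounded.
\end{proof}

\section{Proof of the main theorems}

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}, 1)}]
Since $\kappa_j\lesssim j^{-1/3}$, it suffices to show that $\osc_{[0,\infty)}\kappa_j\to0$ for each $j$ and each sequence of solutions. Let $\Delta_j=\kappa_j-\kappa_{j+1}$. We first prove, for any sequence of compact intervals $I$,
\begin{equation}\label{P}
\liminf_{\ve\to0}\inf_I\Delta_N>0\quad\Longrightarrow\quad\osc_I\kappa_j\to0\ \text{ for }j\le N .
\end{equation}
Call $j<N$ \emph{settled} if $\Delta_j$ either tends to zero uniformly on $I$, or is bounded below on $I$ by a positive constant. This property passes to subsequences and subintervals. We argue by induction on the number of unsettled indices.

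Suppose that all indices are settled, and that the conclusion fails. Pass to a subsequence along which some oscillation is bounded below and the $\kappa_j$ converge to numbers $\kappa_j^*$ at the left ends of the intervals. Stop each interval at the first time when $\max_{j\le N}|\kappa_j(t)-\kappa_j^*|=\gamma$. For small $\gamma$ this time exists and \eqref{H} holds up to it. This contradicts Proposition \ref{core}.

Now let $j$ be unsettled. If $\osc_I\Delta_j\ge2c>0$ along a subsequence, there are subintervals on which $\Delta_j\ge c$ and $\osc\Delta_j\ge c$. On them $j$ is settled, which contradicts the induction hypothesis. So $\osc_I\Delta_j\to0$. Then every subsequence has a further subsequence along which $j$ is settled. This proves \eqref{P}.

We now remove the gap. Say that $j$ \emph{sweeps} $[\alpha,\alpha']$, where $\alpha<\alpha'$, if the range of $\kappa_j$ contains this interval for infinitely many $\ve$. Suppose it does, and let $\alpha<\alpha''<\alpha'$. There are time intervals on which $\kappa_j$ has range exactly $[\frac12(\alpha''+\alpha'),\alpha']$. By \eqref{P}, the minimum of $\Delta_j$ on them tends to zero. So $\kappa_{j+1}\ge\alpha''$ at some time. At another time $\kappa_{j+1}\le\kappa_j=\alpha$. Thus $j+1$ sweeps $[\alpha,\alpha'']$.

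By induction, every $l>j$ sweeps $[\alpha,\frac12(\alpha+\alpha')]$. This contradicts $\kappa_l\lesssim l^{-1/3}$. Hence no index sweeps an interval, which is the assertion.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm1}, 2)}]
It suffices to show that every sequence of solutions has a subsequence along which the conclusion holds for small $\ve$. We may assume that $\kappa_j(0)\to\kappa_j^*$ for all $j$. Let $N$ be the number of $j$ with $4(\kappa_j^*)^2\ge\sigma$. Choose $\kappa'>\kappa^*_{N+1}$ and $\sigma_0$ with $4\kappa'^2<\sigma_0<\sigma$. By part 1), \eqref{H} holds on $I=[0,\infty)$. The last separated interval $I'$ is a half-line, and $k_j(t)=\kappa_j(0)+o(1)$ on it.

Fix a small $\ve$. By \eqref{final} and \eqref{m1}, the functions $b,s^2,s_1,a,\mu^2$ are integrable on $I'$. The $X_j$ have bounded increments on unit intervals, so $|X_j-X_l|\to\infty$ for $j\ne l$. Each $E(\bar U_i)$ in Lemma \ref{rep} is bounded, and its derivative is bounded below by an integrable function. So it converges. Hence each $E(S_{k_j(t)})$ converges. Since $E(S_k)$ is strictly increasing in $k$, $k_j(t)$ has a limit $k_j$. Since $\mu\in L^2$, $X_j(t)/t\to4k_j^2$. By Lemma \ref{modl}, $\la h_j,w\ra$ and its derivative are integrable. So $\la h_j,w\ra\to0$.

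Apply Proposition \ref{vir} with $\vartheta=1$ and $Z=x_0+\sigma_0t$. For large $t$ we have $\Omega\ge1$ on $x>\sigma t$. Hence
\[
\limsup_{t\to\infty}\int_{x>\sigma t}e\le\mathcal V(t_1)+C\int_{t_1}^\infty(b+s^2)+C\int_{t_1}^{t_1+T}\!\!\int\omega e .
\]
As $x_0\to\infty$, the first and last terms tend to zero. Then let $t_1\to\infty$. This proves \eqref{res}.
\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm2}}]
Let $\zeta\in C_c^\infty$. Formula \eqref{expand} also holds with $\bar U=\zeta\one$. Since $E(\zeta\one)\to\|\zeta\|^2$ and $E'(\zeta\one)\to\zeta\one$, it gives
\[
\|U^\ve-\zeta\one\|^2\simeq E(U^\ve)-2\la\zeta,q^\ve\ra+\|\zeta\|^2+o(1),
\]
with constants independent of $\zeta$. At $t=0$, letting $\zeta\to q_0$, we find $E(U^\ve(0))\to\|q_0\|^2$. Let $t_\ve\to t$. By Proposition \ref{lim} and the energy inequality, the upper limit of the right side at time $t_\ve$ is at most $\|q^0(t)-\zeta\|^2$. This proves 1).

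For 2), let $Y_j^\ve(t)$ be the median of the square of the $j$th eigenfunction of $q^\ve(t)$. Consider any sequence $\ve\to0$, $t_\ve\to\infty$. Choose $\kappa'$ and $\sigma_0$ as in the previous proof, so that \eqref{H} holds on $[0,\infty)$. The $Y_j^\ve(0)$ are bounded. Hence $Y_j^\ve(t_\ve)/t_\ve\to4\kappa_j^2$ by \eqref{track}.

By 1), we can choose $t_1\to\infty$ so slowly that $t_1=o(t_\ve^{1/2})$ and $U^\ve(t_1)\to0$ in $L^2(x>t_\ve^{1/2})$. We take $t_1$ outside the null set in Proposition \ref{vir}. We let $A\to\infty$ so slowly that $A^3\le t_1$. By \eqref{track}, $[t_1,\infty)$ is then separated. Take $Z=2t_\ve^{1/2}+\sigma_0(t-t_1)$, so that $\mathcal V(t_1)=o(A)$. By Proposition \ref{vir} and \eqref{final},
\[
\mathcal V(t_\ve)\le o(A)+C\vartheta A+C_\vartheta
\]
for every $\vartheta>0$. Thus $\mathcal V(t_\ve)\le o(A)$.

At time $t_\ve$ we have $\Omega=(\pi+o(1))A$ on $x>\sigma t_\ve$ and within $3A$ of each $X_j$. By \eqref{m3}, $\int\Omega e=o(A)$. So $w(t_\ve)\to0$ in $L^2$ of these regions. In particular the profile of $q^\ve$ at $X_j$ is $Q_{\kappa_j}$, and hence $Y_j^\ve-X_j\to0$. Since $S_{k_j}\to Q_{\kappa_j}\one$, this proves 2).
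\end{proof}

\begin{proof}[\textbf{Proof of Theorem \ref{thm3}}]
It suffices to prove the bounds, with a uniform constant, along any sequence with $\ve\to0$ and $d\to0$. By Theorem \ref{thm1}, 1), \eqref{H} holds with $N=1$, $\kappa_1^*=1$, $\kappa'=\frac14$, $\sigma_0=\frac12$ and $I=I'=[0,\infty)$. Here $s=0$. At $t=0$, the parameters $(k,X)=(1,0)$ solve \eqref{mod} up to $O(d)$. Hence $|k(0)-1|+\|w(0)\|\lesssim d$.

Let $\mathcal N=\sup_t\|w\|^2$, which is finite. We have $\frac d{dt}E(S_k)=\la h,R\ra$. By \eqref{m2} and \eqref{b},
\[
|E(S_{k(t)})-E(S_{k(0)})|\lesssim\delta\int_0^\infty b\lesssim A\delta\,\mathcal N .
\]
Insert \eqref{expand} into $E(U(t))\le E(U(0))$, and use \eqref{m1} and \eqref{m3}. We obtain $c\|w(t)\|^2\le Cd^2+o(1)\mathcal N$. Hence $\mathcal N\lesssim d^2$ and $|k(t)-1|\lesssim d$ for all $t$. This is the orbital bound. The convergence follows from the proof of Theorem \ref{thm1}, 2).
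\end{proof}

\appendix
\section{}
We first derive the relative energy inequality, and then prove Theorem \ref{thm0}. Both are done in the original variables of \eqref{EP}.

\medskip
\noindent\emph{Derivation of \eqref{rel}.} Add the inequalities \eqref{ent} for $\xi$ and $-\xi$, subtract twice the mass equation, divide by $2\xi^2/K$, and let $\xi\to0$. Using the mass equation once more, we obtain
\[
\pa_t\big(\tfrac12n\su^2+Kh(n)\big)+\pa_x\big(n\su(\tfrac12\su^2+K\log n)\big)\le-n\su\Phi_x .
\]
Let $(\bar n,\bar\su,\bar\Phi)$ be smooth and solve the Poisson equation. Let $\mathsf R_1,\mathsf R_2$ be its residuals in the first two equations of \eqref{EP}, and put $\Psi=\Phi-\bar\Phi$. Subtract the first order Taylor polynomial of the energy density at the background, as in \cite{Daf}. This gives
\begin{align*}
&\pa_t\big(\tfrac n2(\su-\bar\su)^2+Kh(n|\bar n)\big)
+\pa_x\big(\tfrac{n\su}2(\su-\bar\su)^2+Kn\su\log\tfrac n{\bar n}-K\bar\su(n-\bar n)\big)\\
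&\quad\le-\bar\su_xn(\su-\bar\su)^2-n(\su-\bar\su)\Psi_x-\tfrac n{\bar n}(\su-\bar\su)(\mathsf R_2-\bar\su\mathsf R_1)-K\tfrac{n-\bar n}{\bar n}\mathsf R_1 .
\end{align*}
The mass equation shows that $n$ is locally Lipschitz in time with values in $H^{-1}$. So $\Phi$ is locally Lipschitz with values in $H^1$. Differentiate $n-\bar n=-\Psi_{xx}+e^{\bar\Phi}(e^\Psi-1)$ in $t$ and multiply by $\Psi$. We find
\begin{multline*}
\pa_t\big(\tfrac12\Psi_x^2+h(e^\Phi|e^{\bar\Phi})\big)+\pa_x\big(\Psi(n\su-\bar n\bar\su)-\Psi\Psi_{xt}\big)\\
=\Psi_x\big(n(\su-\bar\su)+\bar\su(n-\bar n)\big)-\Psi\mathsf R_1-\bar\Phi_te^{\bar\Phi}(e^\Psi-1-\Psi).
\end{multline*}
The sum of the last two formulas, in the scaled variables, is \eqref{rel}. For the constant background it gives $\mathsf E(t)\le\mathsf E(0)$.

\begin{proof}[Proof of Theorem \ref{thm0}]
We may assume $\delta_1\le\frac14$. Put $\Xi=\pa_x(1-\pa_x^2)^{-1}(n-1)$. By the energy inequality, $\|\Phi\|_{H^1}\lesssim\delta_0$, and the $L^1$ norms of $n-1$ and $n\su$ on unit intervals are $O(\delta_0)$. Hence
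\[
|\Phi_x|+|\Xi|+|\Xi_x-(1-n)|+|\Xi_t-n\su|\lesssim\delta_0 .
\]

\emph{Weighted entropies.} Fix $(t_0,x_0)$, and let $\Theta=c_0(|t-t_0|+|x-x_0|)$ with $c_0=c_0(K)$ small. We use $\ell\ge2$ as the parameter. Then $\xi=\xi_\ell\ge\frac34$, and $(1-\xi^2)^{-1}-\ell\in(\frac12,1)$. Put $\mathsf r_\ell=\eta_\xi e^{-\ell(\Xi+\Theta)}$. By \eqref{ent},
\[
\pa_t\mathsf r_\ell+\pa_x((\su+\sqrt K\xi_\ell)\mathsf r_\ell)\le\ell\,\mathsf r_\ell\big[-\su-\sqrt K\xi_\ell(1-n)+C(c_0+\delta_0)(1+|\su|)\big].
\]
Where $n\le\frac12$ and $\su\ge0$, the bracket is negative. Where $n\le\frac12$ and $\su<0$, we have $\eta_\xi(1+|\su|)\lesssim2^{-\ell}$. Suppose that $\mathcal W\le W_0$ on $[0,T]$. Then the bracket is bounded where $n>\frac12$. Thus
\begin{equation}\label{a1}
\pa_t\mathsf r_\ell+\pa_x((\su+\sqrt K\xi_\ell)\mathsf r_\ell)\le\mathsf f_\ell:=Ce^{-\ell\Theta}+C(W_0)\,\ell\,\mathsf r_\ell1_{\{n>1/2\}} .
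\end{equation}
Let $N_\ell=1+\int\mathsf r_\ell(0)+\int_0^T\!\int\mathsf f_\ell$, so that $\int\mathsf r_\ell(t)\le N_\ell$ on $[0,T]$.

\emph{Iteration.} Take $W_0=1$ and $\frac32\ell\le\ell'\le2\ell$. The velocities of $\mathsf r_{\ell'}$ and $\mathsf r_\ell$ differ by the constant $\sqrt K(\xi_{\ell'}-\xi_\ell)\gtrsim1/\ell$. Differentiate the interaction functional $\iint_{x<y}\mathsf r_{\ell'}(x)\mathsf r_\ell(y)$ of Bony \cite{Bony}. We obtain
\[
\int_0^T\!\!\int\mathsf r_\ell\mathsf r_{\ell'}\lesssim\ell N_\ell N_{\ell'} .
\]
Where $n>\frac12$ we have $\mathsf r_{\ell+\ell'}\lesssim\mathsf r_\ell\mathsf r_{\ell'}$. Therefore
\[
N_{\ell+\ell'}\le Ce^{C\delta_0(\ell+\ell')}+C\ell^2N_\ell N_{\ell'} .
\]
Following Moser's method, we iterate along the Fibonacci sequence $\ell_0$, $2\ell_0$, $3\ell_0$, $5\ell_0,\dots$. On $\{\mathcal W\le1\}$ we have $\eta_\xi\le2+C_\ell(n\su^2+h(n))$. So $N_{\ell_0}+N_{2\ell_0}\lesssim\ell_0$ if $\delta_0$ is small in terms of $\ell_0$. Along the sequence it follows that
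\[
\ell^{-1}\log N_\ell\le C\delta_0+C\ell_0^{-1}\log\ell_0,
\]
with $C$ independent of $T,t_0,x_0$. Letting $\ell\to\infty$, we get the same bound almost everywhere for $\log n+\su/\sqrt K-\Xi-\Theta$. Vary $(t_0,x_0)$, and use the symmetry $(x,\su)\mapsto(-x,-\su)$. Choose $\ell_0$ large and then $\delta_0$ small. We conclude that $\mathcal W\le1$ on $[0,T]$ implies $\mathcal W\le\delta_1$ on $[0,T]$.

\emph{Continuation.} Suppose that $\mathcal W\le\delta_1$ on $[0,T]$, where $T=0$ is allowed. Let $W_0$ be any bound for $\mathcal W$ on $[0,T+1]$. Apply Gronwall's lemma to \eqref{a1} and let $\ell\to\infty$. This gives $\mathcal W(t)\le\delta_1+C\delta_0+C(W_0)(t-T)$ for $T\le t\le T+1$. So $\mathcal W\le1$ somewhat beyond $T$. Hence $\mathcal W\le\delta_1$ for as long as the solution is defined.

\emph{Existence.} We use the compactness theorem of Huang and Wang \cite{HW}. It states that a sequence $(n,n\su)$ has an almost everywhere convergent subsequence if $0\le n\le C$, $|\su|\le C+\sqrt K|\log n|$, and the left side of \eqref{ent} is compact in $H^{-1}_{loc}$ for each $|\xi|<1$.

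Consider data with $\mathcal W\le\frac14$ and small energy. The set $\{\mathcal W\le\frac14\}$ is convex in $(n,n\su)$. So the data can be approximated by BV data in this set that stay away from vacuum and equal $(1,0)$ outside a compact set. On time steps of length $\tau$, solve the homogeneous isothermal Euler equations by Nishida's theorem \cite{Nis,PRV}. This gives BV entropy solutions without vacuum, and it increases neither $\sup\mathcal W$ nor the fluid energy. After each step, replace $\su$ by $\su-\tau\chi(\tau x)\Phi_x$. Here $\Phi$ is obtained by contraction, with $\|\Phi\|_{H^2}\lesssim\|n-1\|$.

This replacement multiplies the fluid energy by at most $1+C\tau$, and increases $\sup\mathcal W$ by at most $C\tau\|n-1\|$. Hence $\mathcal W\le1$ and the energy stays small on $[0,1]$. The left side of \eqref{ent} is bounded in $W^{-1,\infty}$, and it is the sum of a nonpositive measure and a locally bounded measure. So it is a locally bounded measure, and it is compact in $H^{-1}_{loc}$ by Murat's lemma. As $\tau\to0$, a subsequence converges almost everywhere, and $\Phi_x$ converges locally uniformly. The measure bound also shows that the values of $\eta_\xi$ at the discrete times have the same weak limit as $\eta_\xi$. The limit is therefore an entropy solution on $[0,1]$.

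By the bounds already proved, we can restart at $t=1,2,\dots$. The entropy inequalities persist across these times because $\eta_\xi$ is convex.
\end{proof}

\begin{thebibliography}{99}
\bibitem{BCK} J. Bae, J. Choi and B. Kwon, Formation of singularities in plasma ion dynamics, \emph{Nonlinearity} 37 (2024).
\bibitem{BCM} J. Bae, S. Cuccagna and M. Maeda, Conditional asymptotic stability of solitary waves of the Euler-Poisson system on the line, arXiv:2603.05334.
\bibitem{BK19} J. Bae and B. Kwon, Small amplitude limit of solitary waves for the Euler-Poisson system, \emph{J. Differential Equations} 266 (2019).
\bibitem{BK22} J. Bae and B. Kwon, Linear stability of solitary waves for the isothermal Euler-Poisson system, \emph{Arch. Ration. Mech. Anal.} 243 (2022).
\bibitem{Bony} J.-M. Bony, Solutions globales born\'ees pour les mod\`eles discrets de l'\'equation de Boltzmann, en dimension 1 d'espace, \emph{Journ\'ees \'Equations aux D\'eriv\'ees Partielles} (1987).
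\bibitem{Bou} J. Bourgain, Fourier transform restriction phenomena for certain lattice subsets and applications to nonlinear evolution equations II, \emph{Geom. Funct. Anal.} 3 (1993).
\bibitem{CDMS} S. Cordier, P. Degond, P. Markowich and C. Schmeiser, Travelling wave analysis of an isothermal Euler-Poisson model, \emph{Ann. Fac. Sci. Toulouse Math.} 5 (1996).
\bibitem{CP} S. Cordier and Y.-J. Peng, Syst\`eme Euler-Poisson non lin\'eaire. Existence globale de solutions faibles entropiques, \emph{RAIRO Mod\'el. Math. Anal. Num\'er.} 32 (1998).
\bibitem{Daf} C. Dafermos, The second law of thermodynamics and stability, \emph{Arch. Ration. Mech. Anal.} 70 (1979).
\bibitem{DT} P. Deift and E. Trubowitz, Inverse scattering on the line, \emph{Comm. Pure Appl. Math.} 32 (1979).
\bibitem{ES} W. Eckhaus and P. Schuur, The emergence of solitons of the Korteweg-de Vries equation from arbitrary initial conditions, \emph{Math. Methods Appl. Sci.} 5 (1983).
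\bibitem{FP} G. Friesecke and R. Pego, Solitary waves on Fermi-Pasta-Ulam lattices IV, \emph{Nonlinearity} 17 (2004).
\bibitem{GGKM} C. Gardner, J. Greene, M. Kruskal and R. Miura, Method for solving the Korteweg-de Vries equation, \emph{Phys. Rev. Lett.} 19 (1967).
\bibitem{GP} Y. Guo and X. Pu, KdV limit of the Euler-Poisson system, \emph{Arch. Ration. Mech. Anal.} 211 (2014).
\bibitem{HS} M. Haragus and A. Scheel, Linear stability and instability of ion-acoustic plasma solitary waves, \emph{Physica D} 170 (2002).
\bibitem{HJ} Y. Hong and J. Jang, Long-time Korteweg-de Vries approximation for the Fermi-Pasta-Ulam-Tsingou system, arXiv:2609.30668.
\bibitem{HW} F. Huang and Z. Wang, Convergence of viscosity solutions for isothermal gas dynamics, \emph{SIAM J. Math. Anal.} 34 (2002).
\bibitem{KL} H. Koch and R. Liu, The Fermi-Pasta-Ulam system and the Korteweg-de Vries equation: a low-regularity continuum limit, arXiv:2609.27190.
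\bibitem{KMM} M. Kowalczyk, Y. Martel and C. Mu\~noz, Soliton dynamics for the 1D NLKG equation with symmetry and in the absence of internal modes, \emph{J. Eur. Math. Soc.} 24 (2022).
\bibitem{LLS} D. Lannes, F. Linares and J.-C. Saut, The Cauchy problem for the Euler-Poisson system and derivation of the Zakharov-Kuznetsov equation, in \emph{Studies in Phase Space Analysis with Applications to PDEs}, Birkh\"auser, 2013.
\bibitem{MaMi} M. Maeda and T. Mizumachi, A note on the non-existence of small non-trivial compact solutions for Euler-Poisson equation in 1D, arXiv:2603.19662.
\bibitem{MM} Y. Martel and F. Merle, Asymptotic stability of solitons for subcritical generalized KdV equations, \emph{Arch. Ration. Mech. Anal.} 157 (2001).
\bibitem{MeV} F. Merle and L. Vega, $L^2$ stability of solitons for KdV equation, \emph{Int. Math. Res. Not.} (2003).
\bibitem{Miz03} T. Mizumachi, Weak interaction between solitary waves of the generalized KdV equations, \emph{SIAM J. Math. Anal.} 35 (2003).
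\bibitem{Miz09} T. Mizumachi, Asymptotic stability of lattice solitons in the energy space, \emph{Comm. Math. Phys.} 288 (2009).
\bibitem{Miz13} T. Mizumachi, Asymptotic stability of $N$-solitary waves of the FPU lattices, \emph{Arch. Ration. Mech. Anal.} 207 (2013).
\bibitem{MT} T. Mizumachi and N. Tzvetkov, Stability of the line soliton of the KP-II equation under periodic transverse perturbations, \emph{Math. Ann.} 352 (2012).
\bibitem{MoV} L. Molinet and S. Vento, Improvement of the energy method for strongly nonresonant dispersive equations and applications, \emph{Anal. PDE} 8 (2015).
\bibitem{Nis} T. Nishida, Global solution for an initial boundary value problem of a quasilinear hyperbolic system, \emph{Proc. Japan Acad.} 44 (1968).
\bibitem{PRV} F. Poupaud, M. Rascle and J.-P. Vila, Global solutions to the isothermal Euler-Poisson system with arbitrarily large data, \emph{J. Differential Equations} 123 (1995).
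\bibitem{RS} F. Rousset and C. Sun, Transverse asymptotic stability of line solitary waves for the ionic Euler-Poisson system, arXiv:2507.23572.
\bibitem{WT} H. Washimi and T. Taniuti, Propagation of ion-acoustic solitary waves of small amplitude, \emph{Phys. Rev. Lett.} 17 (1966).
\bibitem{ZF} V. Zakharov and L. Faddeev, Korteweg-de Vries equation: a completely integrable Hamiltonian system, \emph{Funct. Anal. Appl.} 5 (1971).
\bibitem{Zhou} Y. Zhou, Uniqueness of weak solution of the KdV equation, \emph{Int. Math. Res. Not.} (1997).
\end{thebibliography}

\end{document}
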